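\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\f}{\mathfrak}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Alt}{\mathfrak{A}_5}
\newcommand{\Sm}{\mathfrak{S}_5}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title{On icosahedral cusp forms and quintic fields}
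\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Langlands' reciprocity conjecture predicts that a cusp form on $GL(2)$ of icosahedral type is governed by a Galois extension with group $\Alt$. We construct this extension, over any number field, for two cusp forms which have the same symmetric cube but are neither twists of each other nor of solvable type. Their tensor product and symmetric fourth power are then attached to Artin representations. The result applies to Maass forms. The proof uses a square-integrable residue of an Eisenstein series on $E_8$. Its unitarity forces the projective Satake parameters to have finite order, and one of its Fourier coefficients is indexed by the required quintic field.
\end{abstract}

\section{Introduction}

Deligne and Serre \cite{DS} attached Artin representations to holomorphic cusp forms of weight one. The same is expected for Maass forms of eigenvalue $\frac14$, and for their analogs over other number fields, but their geometric method does not apply to these. For a form of dihedral, tetrahedral or octahedral type the expected extension is solvable, and can be reached by class field theory and cyclic base change. The icosahedral case asks for a nonsolvable extension to be built out of a cusp form.

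This obstacle has been met from two sides. Sarnak \cite{Sa} showed that Maass forms with integer Hecke eigenvalues come from solvable Galois representations. Brumley \cite{Br} treated quadratic integer eigenvalues, leaving aside the field $\Q(\sqrt5)$, where the icosahedral forms live. Ramakrishnan \cite{R2} asked whether a cusp form can be recovered from its symmetric cube. He showed that, apart from twists and the solvable types, failure forces a certain $L$-function to have the pole it would have for an icosahedral Galois representation. To our knowledge no number field has been produced in either setting. We produce one in both.

Let $\varrho_4$ and $\varrho_5$ be the irreducible representations of the alternating group $\Alt$ of dimensions 4 and 5. Recall that $\Sym^4\pi$ is cuspidal unless $\pi$ is of dihedral, tetrahedral or octahedral type \cite{K1,KS}.

\begin{thm}\label{thm:main}
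Let $F$ be a number field, and let $\pi,\pi'$ be unitary cuspidal representations of $GL_2(\A_F)$ with the same central character $\omega$. Suppose that $\Sym^3\pi\cong\Sym^3\pi'$, that $\Sym^4\pi$ is cuspidal, and that $\pi'$ is not a twist of $\pi$. Then there is a quintic field $K/F$, whose normal closure has Galois group $\Alt$, such that for all but finitely many places $v$ the Satake parameters of
$$\pi\boxtimes\pi'^\vee\qquad\text{and}\qquad \Sym^4\pi\otimes\omega^{-2}$$
are $\varrho_4(\operatorname{Frob}_v)$ and $\varrho_5(\operatorname{Frob}_v)$.
\end{thm}

\noindent
Thus $\zeta_K(s)=\zeta_F(s)L(s,\pi\times\pi'^\vee)$ up to finitely many Euler factors. The ratio of the two Satake parameters of $\pi_v$ is a root of unity of the same order as $\operatorname{Frob}_v$, so $\pi$ satisfies the Ramanujan conjecture at almost every place. Nothing is assumed about algebraicity or about the archimedean components.

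\begin{cor}\label{cor:maass}
Let $\pi,\pi'$ be cuspidal representations of $PGL_2(\A_F)$, with $\Sym^4\pi$ cuspidal. Suppose that for almost all $v$ their unitarily normalized Hecke eigenvalues $a_v,a_v'$ are Galois conjugate elements of $\Z[\frac{1+\sqrt5}2]$. Then there is a quintic field $K/F$ with group $\Alt$ such that, for almost all $v$, exactly $a_va_v'+1$ places of $K$ have degree one over $v$.
\end{cor}

These results stop short of the full reciprocity law for $\pi$ itself. In the corollary, $\operatorname{Frob}_v$ determines $a_v$ only up to sign and Galois conjugation, and we do not show that these choices are made as a two-dimensional Artin representation would make them.

Our starting point is the method of Hundley and Miller \cite{HM}, who proved that certain representations are unitary by finding them inside square-integrable residues of Eisenstein series. (See \cite{He,AIMV} for recent progress on their problem.) We form such a residue on $E_8$ at the point attached to the orbit $E_8(a_7)$, but induce from cusp forms built out of $\pi$ and $\pi'$. Unitarity is then a constraint on the inducing data, and it confines the Satake parameters to $\Alt$ (Proposition~\ref{prop:unitary}). Next, the exponent of the constant term forces a nonzero Fourier coefficient attached to $E_8(a_7)$ (Theorem~\ref{thm:fourier}). Such coefficients are indexed by quintic algebras. Finally, a calculation over the residue field identifies Frobenius with the Satake parameter (Proposition~\ref{prop:match}).

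Several of the ingredients have precedents. Using the unitarity of residues as an obstruction is a theme of Kim's work, and Kim and Shahidi \cite{KS} used the same parabolic subgroup to study symmetric power $L$-functions. For $G_2$, Gan, Gurevich and Jiang \cite{GGJ} showed that the Fourier coefficients of the analogous representations single out a cubic algebra, which there is known in advance. Section~\ref{sec:fourier} uses the deformation of Whittaker pairs of Gomez, Gourevitch and Sahi \cite{GGS}, and is close in spirit to the raising of orbits in \cite{JLS}. Section~\ref{sec:finite} rests on the work of Kawanaka \cite{Ka} and Lusztig \cite{L2}. The opposite passage, from a modular icosahedral representation to the automorphy of $\zeta_K/\zeta_F$, is due to Kim \cite{K2}.

\section{The group $E_8$}\label{sec:E8}

Let $G$ be the split group of type $E_8$, with Lie algebra $\g$, split maximal torus $T$ and Weyl group $W$. We identify roots with coroots, so that $G(\C)$ is also the dual group. Take vectors $a_0,\dots,a_4$ and $b_{-2},\dots,b_2$ with $(a_i,a_j)=\delta_{ij}-\frac15$, $(b_i,b_j)=\delta_{ij}-\frac15$ and $(a_i,b_j)=0$. The roots are
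\begin{equation}\label{roots}
a_i-a_j,\qquad b_i-b_j,\qquad \pm(a_i+b_j+b_k),\qquad \pm(a_i+a_j-b_k),
\end{equation}
where two indices on the same letter are distinct. The vector $z=-5a_0$ is a fundamental weight, with $|z|^2=20$. Viewed as a cocharacter, it defines a grading $\g=\bigoplus_{|j|\le5}\g_j$ and a maximal parabolic subgroup $P=MN$, with $\f m=\g_0$ and $\f n=\g_{>0}$. The derived group of $M$ is $SL_4\times SL_5$. Put $\f n^-=\g_{<0}$.

Let $x_0$ be the sum of negative simple root vectors of $\f m$, and complete it to an $\f{sl}_2$-triple $(e_0,h_0,x_0)$ in $\f m$. Then $|h_0|^2=60$ and $(h_0,z)=0$. Writing $[m]$ for the irreducible $\f{sl}_2$-module of dimension $m$, the Clebsch--Gordan formula gives
\begin{equation}\label{graded}
\begin{array}{c|c|c|l}
j&\g_j&\dim&\text{restriction to }(e_0,h_0,x_0)\\ \hline
1&\C^4\otimes\Lambda^2\C^5&40&[10]+[8]+2[6]+2[4]+[2]\\
2&\Lambda^2\C^4\otimes(\C^5)^*&30&[9]+[7]+2[5]+[3]+[1]\\
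3&(\C^4)^*\otimes\C^5&20&[8]+[6]+[4]+[2]\\
4&\Lambda^2(\C^5)^*&10&[7]+[3]\\
5&\C^4&4&[4]
\end{array}
\end{equation}
The orbit of $x_0$ therefore has dimension 200, and every $[m]$ in $\g_{\pm j}$ has $m+1\ge j$. With $\g^x$ denoting the centralizer of $x$, we also read off
\begin{equation}\label{traces}
\operatorname{tr}(z\,|\,\f n)=220,\qquad \operatorname{tr}\big(z\,|\,\f n/(\f n\cap\g^{x_0})\big)=220-44=176 .
\end{equation}

Let $\cO$ be the nilpotent orbit $E_8(a_7)$. It is distinguished, has dimension 208, and has neutral element $2z$ (see \cite[Chapter 13]{Ca} for the data on orbits used below). It is the Richardson orbit of $P$, and also of a parabolic subgroup $Q$ with Levi factor of type $A_5+A_1$. It meets $\g_{-1}$ in the open $M$-orbit, whose elements we call {\it generic}. The stabilizer $M_x$ of a generic $x$ is geometrically isomorphic to $\Sm$. If $x$ is defined over a field $k$ of characteristic zero or of large characteristic, the Galois action on $M_x$ gives a homomorphism
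\begin{equation}\label{gammax}
\gamma_x:\operatorname{Gal}(\bar k/k)\longrightarrow\operatorname{Aut}(\Sm)=\Sm,
\end{equation}
well defined up to conjugacy. In other words $x$ determines a quintic algebra, as in \cite{WY}.

\begin{lem}\label{lem:norm}
If $\cO'\ne\cO$ is an orbit in $\overline{\cO}$, its neutral element $h'$ satisfies $|h'|^2<80$.
\end{lem}
\begin{proof}
In the adjoint representation, the Jordan type of $\cO'$ is below that of $\cO$ in the dominance order. It is strictly below, because the number of blocks is the dimension of the centralizer. The trace of $(\operatorname{ad}h')^2$ is the sum of the strictly convex function $(m^3-m)/3$ over the block sizes $m$. Hence $|h'|<|2z|$.
\end{proof}

\section{Symmetric cubes and $L$-functions}\label{sec:L}

From now on $\pi$ and $\pi'$ are as in Theorem~\ref{thm:main}. By \cite{R1,K1,KS}, the representations
$$\tau_4=\pi\boxtimes\pi'^\vee,\qquad \tau_5=\Sym^4\pi\otimes\omega^{-2},\qquad \Ad\pi$$
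of $GL_4$, $GL_5$ and $GL_3$ are cuspidal. (For $\tau_4$ this uses that $\pi,\pi'$ are not dihedral and not twists of each other.) They are self-dual, with trivial central characters.

Let $\Sigma$ be a finite set of places containing the archimedean and ramified ones; it will be enlarged finitely many times. For $v\notin\Sigma$ let $q=q_v$ be the size of the residue field. Divide the Satake parameters of $\pi_v$ and $\pi'_v$ by a common square root of their determinant, obtaining $\alpha^{\pm1}$ and $\alpha'^{\pm1}$. The hypothesis says that $\{\alpha^{\pm1},\alpha^{\pm3}\}=\{\alpha'^{\pm1},\alpha'^{\pm3}\}$. So either $\alpha'=\alpha^{\pm1}$, or $\alpha'=\alpha^{\pm3}$ and $\alpha$ has order 8, 5 or 10. The Satake parameter $c_v\in SL_4(\C)\times SL_5(\C)\subset G(\C)$ of $\tau_4\otimes\tau_5$ is accordingly of one of three types:
\begin{equation}\label{types}
\begin{array}{lll}
\text{(I)}&(1,1,u,u^{-1}),&(u^{-2},u^{-1},1,u,u^2),\quad u=\alpha^2;\\
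\text{(II)}&(-1,-1,i,-i),&(-1,-i,1,i,-1);\\
\text{(III)}&(\zeta,\zeta^2,\zeta^3,\zeta^4),&(\zeta^{-2},\zeta^{-1},1,\zeta,\zeta^2),\quad \zeta=e^{2\pi i/5}.
\end{array}
\end{equation}
These are the values of $c_v$ on $a_1,\dots,a_4$ and $b_{-2},\dots,b_2$; its value on $a_0$ is 1. In type (I), either $|u|=1$, or $u=q^{2\theta}$ with $0<|\theta|\le\frac19$ \cite{KS}.

For $\delta\in\Alt$ put $c(\delta)=(\varrho_4(\delta),\varrho_5(\delta))$. Its conjugacy class depends only on the order of $\delta$. For $\delta$ of order 1, 2 or 3 it is of type (I) with $u$ of the same order, and for $\delta$ of order 5 it is of type (III).

Let $L^\Sigma(s,r_j)$ be the partial $L$-function defined by the action of the $c_v$ on $\g_j$.

\begin{lem}\label{lem:pole}
Each $L^\Sigma(s,r_j)$ is an absolutely convergent Euler product near $\operatorname{Re}s\ge2$. Moreover
$$L^\Sigma(s,r_1)=L^\Sigma(s,\tau_5\times\tau_5)\,L^\Sigma(s,\tau_5\times\Ad\pi),$$
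and this function has a pole at $s=1$.
\end{lem}
\begin{proof}
The eigenvalues of $c_v$ on $\g$ have absolute value at most $q^{8/9}$, which gives the convergence. The set of parameters (\ref{types}) is stable under taking powers, so for the identity it suffices to compare traces. Let $\chi_k$ be the trace of $\Sym^k$ at $(\alpha,\alpha^{-1})$. In type (I), the two traces are $(\chi_2+1)(\chi_6+\chi_2)$ and $\chi_4(\chi_4+\chi_2)$, and both equal $\chi_8+2\chi_6+2\chi_4+2\chi_2+1$. In types (II) and (III) both traces vanish. At $s=1$ the first factor has a pole \cite{JS} and the second is nonzero \cite{Sh}.
\end{proof}

\section{A residual Eisenstein series}\label{sec:residue}

The center of $M$ is the split torus $z(\mathbb G_m)$, and the quotient by it is $PGL_4\times PGL_5$. Thus $\tau_4\otimes\tau_5$ pulls back to a generic cuspidal representation $\tau$ of $M(\A)$, trivial on the center. Let $I(s)$ be unitarily induced from $\tau$ twisted by the character with exponent $sz$, and let $E(f,s)$ be the Eisenstein series of a flat section $f$. We refer to \cite{MW2} for the general theory.

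The constant term of $E(f,s)$ along $P$ is $f_s+M(s)f_s$. Its constant terms along the other proper standard parabolic subgroups vanish. If $f=\otimes f_v$ is spherical outside $\Sigma$, Langlands' formula reads
\begin{equation}\label{GK}
M(s)f_s=\prod_{j=1}^5\frac{L^\Sigma(js,r_j)}{L^\Sigma(1+js,r_j)}\ \bigotimes_{v\in\Sigma}M_v(s)f_{v,s}\ \otimes\ \bigotimes_{v\notin\Sigma}f^\circ_{v,-s}.
\end{equation}
Write $J(c)$ for the irreducible spherical representation of $G(F_v)$ with Satake parameter $c$.

\begin{prop}\label{prop:residue}
There is an irreducible subrepresentation $\Pi$ of $L^2(G(F)\backslash G(\A))$ whose smooth vectors $\Phi$ have the following properties.
\begin{enumerate}
\item[1)] The constant term of $\Phi$ vanishes along every proper parabolic subgroup not conjugate to $P$.
\item[2)] If $\Phi\ne0$, its constant term $\Phi_P$ is a nonzero element of $I(-1)$. In particular $\Phi_P(z(a)g)=|a|^{90}\Phi_P(g)$ for $a\in\A^\times$.
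\end{enumerate}
For almost all $v$, the component $\Pi_v$ is $J(c_vq^z)$, and is unitary.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:pole}, the product of $L$-functions in (\ref{GK}) has a pole at $s=1$. For $v\in\Sigma$ we may choose $f_v$ so that $M_v(s)f_{v,s}$ does not vanish at $s=1$. Indeed, on a section with small support in the open cell the intertwining integral is entire and has a nonzero value, and $K_\infty$-finite vectors are dense (compare \cite[\S9]{HM}). So $E(f,s)$ has a pole at $s=1$ for some $f$.

Such a pole is simple \cite[IV.3.11]{MW2}. The residues form a quotient of $I(1)$, and their only cuspidal exponent is $-z$. They are therefore square-integrable by Langlands' criterion \cite[I.4.11]{MW2}. Let $\Pi$ be an irreducible summand of the space they span. The exponent in 2) is $\frac12\cdot220-|z|^2=90$, by (\ref{traces}).
\end{proof}

\section{Spherical representations and unitarity}\label{sec:unitary}

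Fix $v\notin\Sigma$, with residue field $k$. Let $\cK$ be the hyperspecial subgroup of integral points of $G(F_v)$, and $\cK^+$ the kernel of $\cK\to G(k)$. The constituents of the permutation representation of $G(k)$ on its flag variety are indexed by the irreducible representations $\varphi$ of $W$. We denote them by $V_\varphi$, with $V_1$ trivial. We have $J(c)^{\cK^+}=\bigoplus m_\varphi V_\varphi$, and we let $A(c)$ be the $W$-module $\bigoplus m_\varphi\varphi$.

Let $\cB_e$ be the Springer fiber of a nilpotent $e$, with $W$ acting trivially on $H^0(\cB_e)$. By the {\it Springer representation of $e$} we mean the one attached to the trivial local system. The constituents of $H^*(\cB_e)$ belong, under the Springer correspondence, to orbits whose closure contains $e$, and the Springer representation of each such orbit occurs \cite{BoM}. If $e$ lies in a Levi subgroup $L$, then $H^*(\cB_e)\cong\Ind_{W_L}^WH^*(\cB^L_e)$ \cite{AL}. We need the following known results.

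\begin{thm}\label{thm:hecke}
Write $c=c_0q^\lambda$, with $c_0$ compact and $\lambda$ real. Let $H$ be the (connected) centralizer of $c_0$ in $G(\C)$, and $X$ the irreducible spherical module with central character $\lambda$ for the graded Hecke algebra of $H$.
\begin{enumerate}
\item[1)] (\cite{L1,BM2}) $A(c)\cong\Ind_{W_H}^WX$, and $J(c)$ is unitary if and only if $X$ is.
\item[2)] (\cite{KL,BM1}) Let $L$ be a Levi subgroup of $H$, and $e$ a distinguished nilpotent of $L$ with neutral element $h$. If $\lambda-\frac12h$ is central in $L$, then $X$ embeds as a $W_H$-module in $\Ind_{W_L}^{W_H}H^*(\cB_e^L)$. If $L=H$, then $X$ contains the Springer representation of $e$.
\item[3)] (\cite[\S5]{BCT}) Consider an irreducible unitary module with real central character $\lambda$ for the graded Hecke algebra of a simple group of rank at least 2. If it contains the Springer representation of a distinguished nilpotent with neutral element $h$, then $|\lambda|\le|\frac12h|$. If it is not one-dimensional, the same bound holds with $h$ the subregular neutral element.
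\end{enumerate}
\end{thm}

\begin{prop}\label{prop:unitary}
For almost all $v$ there is $\delta_v\in\Alt$ such that $c_v=c(\delta_v)$.
\end{prop}
\begin{proof}
By Proposition~\ref{prop:residue}, it suffices to show that $J(c_vq^z)$ is not unitary in type (II), nor in type (I) unless $u$ has order 1, 2 or 3.

In type (I) we have $c_v=\eta(u)$, where the cocharacter $\eta$ takes the values $0,0,0,1,-1$ on $a_0,\dots,a_4$ and $k$ on $b_k$. It is orthogonal to $z$, and its values on roots lie in $[-4,4]$. By (\ref{roots}) it vanishes on 46 roots. These form a Levi subgroup $L$ of type $D_5+A_2$, with simple roots
$$a_2+b_1+b_{-1},\quad a_1-a_2,\quad a_2+b_2+b_{-2},\quad a_3+b_0+b_{-1},\quad a_4+b_0+b_1$$
for $D_5$, and $a_3+b_1+b_{-2}$, $a_4+b_{-1}+b_2$ for $A_2$. The roots on which $\eta=\pm4$ are, up to sign, $b_2-b_{-2}$, $a_3+b_1+b_2$ and $a_4+b_{-1}+b_{-2}$. All of them are orthogonal to this $D_5$.

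Suppose $|u|=1$ and $u$ does not have order 1, 2 or 3. Then $D_5$ is a simple factor of the centralizer $H$ of $c_v$. The values of $z$ on its simple roots are $1,0,1,1,1$, so in the usual coordinates $z$ projects to $(3,2,2,1,0)$. This is not conjugate to $\rho$, so the spherical module is not one-dimensional. Its squared length is 18, whereas half the subregular neutral element is $(3,2,1,1,0)$, of squared length 15. Parts 1) and 3) of Theorem~\ref{thm:hecke} rule out unitarity.

Suppose $u=q^{2\theta}$ with $0<|\theta|\le\frac19$. Then $c_vq^z=q^\lambda$ with $\lambda=z+2\theta\eta$, and no root outside $L$ is integral on $\lambda$. The rank one intertwining operators for those roots are thus invertible. Factoring the long intertwining operator, whose image is $J(q^\lambda)$, we see that $J(q^\lambda)$ is fully induced from the spherical representation of $L$ with parameter $q^\lambda$. The $W$-structure of this induced representation does not depend on $\theta$, and at $\theta=0$ it has $J(q^z)$ as a subquotient. By part 2) of Theorem~\ref{thm:hecke}, $A(q^\lambda)$ therefore contains the Springer representation of $\cO$. Since $|\lambda|>|z|$, part 3) rules out unitarity.

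In type (II), $c_v$ is trivial on 52 roots, and $H$ has type $D_5+A_3$. Simple roots are
$$a_1-a_2,\quad a_2+b_0+b_{-2},\quad b_2-b_{-2},\quad a_3+b_1+b_{-2},\quad a_4+b_{-1}+b_{-2}$$
for $D_5$, and $a_3+b_0+b_{-1}$, $a_1+a_2-b_0$, $a_4+b_0+b_1$ for $A_3$. On the last three $z$ takes the values $1,2,1$. Its projection to $A_3$ is therefore longer than $\rho$, and part 3) applies once more.
\end{proof}

We next examine the four surviving representations. As usual, $b(\varphi)$ is the lowest symmetric power of the reflection representation in which $\varphi$ occurs.

\begin{prop}\label{prop:types}
Let $\delta\in\Alt$, let $J=J(c(\delta)q^z)$, and let $\varphi$ be a constituent of $A(c(\delta)q^z)$.
\begin{enumerate}
\item[1)] $J$ is a subquotient of a representation induced from an unramified character of $Q$ if $\delta$ has order 3, and of $P$ otherwise.
\item[2)] If $\delta$ has order 1, 2 or 3, then $\varphi$ belongs to an orbit whose closure contains $E_8(a_7)$, $D_6(a_2)$ or $E_6(a_3)+A_1$, respectively.
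\item[3)] $b(\varphi\otimes\sgn)\ge18$ if $\delta\neq1$, and $b(\varphi\otimes\sgn)\ge20$ if $\delta$ has order 5.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\f h=\bigoplus\f h_j$ be the centralizer of $c(\delta)$ in $\g$. The dimensions in Table~\ref{tab:H} follow from (\ref{graded}) and the characters of $\varrho_4$ and $\varrho_5$. In each case $\dim\f h_0=\dim\f h_1$. Since $H_0$ has an open orbit in $\f h_1$, a point $e$ of that orbit has finite stabilizer. Hence $H$ is semisimple, and $e$ is distinguished with neutral element $2z$. The order of $\delta$ and $\dim\f h$ then determine $H$, and the dimension $\dim\f h_0$ of the centralizer of $e$ determines its orbit.

\begin{table}[h]
$$\begin{array}{|c|c|c|c|}\hline
\text{order of }\delta&\dim\f h_0,\dots,\dim\f h_5&H&e\\ \hline
1&40,40,30,20,10,4&E_8&E_8(a_7)\\
2&20,20,14,10,4,2&D_8&(7,5,3,1)\\
3&14,14,10,6,4,2&E_6+A_2&E_6(a_3)+A_2\\
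5&8,8,6,4,2,0&A_4+A_4&\text{regular}\\ \hline
\end{array}$$
\caption{The centralizers of the elements $c(\delta)$.}\label{tab:H}
\end{table}

We now list Levi subgroups $L$ of $H$, and distinguished nilpotents in them, to which part 2) of Theorem~\ref{thm:hecke} applies after conjugation by $W_H$. The nilpotent is regular unless another is named.
\begin{itemize}
\item Order 5: here $z=\rho_H$, so we may take $A_4+A_4$ or $A_4+A_3$.
\item Order 1: $E_8$ with the orbit $E_8(a_7)$, or the $A_4+A_3$ just found.
\item Order 2: here $z=(3,2,2,1,1,1,0,0)$. The rearrangements $(3,2,1,0,-1\,|\,2,1,0)$, $(2,1,0,-1\,|\,3,2,1,0)$ and $(1,0\,|\,3,2,2,1,1,0)$ give $A_4+A_3$, $A_3+D_4$, and $D_6$ with the orbit $D_6(a_2)=(7,5)$.
\item Order 3: the orbit $E_6(a_3)$ contains the regular nilpotent of a subsystem $A_5+A_1$ of $E_6$ \cite{So}. So we may take $A_5+A_2$, or $A_5+A_1$, or $E_6+A_1$ with the orbit $E_6(a_3)+A_1$. In the last two, $A_1$ lies in the factor $A_2$.
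\end{itemize}
The subgroups of types $A_4+A_3$, $A_5+A_1$, $D_6$ and $E_6+A_1$ in this list are also Levi subgroups of $G(\C)$. For the first two, $c(\delta)q^z$ is $q^{\rho_L}$ times a central element of $L$, which proves 1). Using $E_8$, $D_6$ and $E_6+A_1$, we find that $\varphi$ occurs in $H^*(\cB_e)$ for $e$ in the orbit named in 2).

Finally, if the nilpotent is regular then $\varphi\otimes\sgn$ occurs in $\Ind_{W_L}^W\sgn$, so $b(\varphi\otimes\sgn)$ is at least the number of positive roots of $L$. This number is 18 for $A_3+D_4$ and $A_5+A_2$, and 20 for $A_4+A_4$.
\end{proof}

\section{Fourier coefficients}\label{sec:fourier}

Fix a nontrivial character $\psi$ of $F\backslash\A$, and let $\langle\cdot,\cdot\rangle$ be the Killing form. For $S\in\f a=X_*(T)\otimes\R$, let $\g^S_r$ be the $r$-eigenspace of $S$, and let $U_S$ be the unipotent group with Lie algebra $\g^S_{>1}$. Each $y\in\g^S_{\ge-2}(F)$ defines a character $\psi_y(\exp X)=\psi(\langle y,X\rangle)$ of $U_S(\A)$, and hence a Fourier coefficient
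\begin{equation}\label{coefficient}
\cF_{S,y}(g)=\int_{U_S(F)\backslash U_S(\A)}\Phi(ug)\,\overline{\psi_y(u)}\,du .
\end{equation}
We say that $(S,y)$ {\it occurs} if this is nonzero for some smooth $\Phi\in\Pi$. The {\it leading term} of $y$ is its component in $\g^S_{-2}$, which is nilpotent.

\begin{thm}\label{thm:fourier}
There is a generic $x\in\g_{-1}(F)$ such that $(2z,x)$ occurs.
\end{thm}

\noindent Note that $U_{2z}=N$. For the proof, let $\cS$ be the set of $S\in\f a$ for which some pair $(S,y)$ occurs whose leading term has an orbit of dimension greater than 200.

\begin{lem}\label{lem:raise}
$\cS$ contains an element $S$ with $|S|^2\ge80$.
\end{lem}
\begin{proof}
Suppose not. Put $S_t=h_0+tz$, so that $|S_t|^2=60+20t^2$. Call $t$ {\it critical} if $S_t$ has the eigenvalue 1. Since $h_0$ has even eigenvalues on $\f m$, this eigenspace is then $A_+\oplus A_-$, with $A_+\subset\f n$ and $A_-\subset\f n^-$.

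Let $t\ge0$ be critical and $\epsilon>0$ small. The group $U_{S_{t\pm\epsilon}}$ is $U_{S_t}\exp(A_\pm)$. The form $\langle x_0,[X,Y]\rangle$ on $A_+\oplus A_-$ has radical $C=\g_1^{S_t}\cap\g^{x_0}$. This lies in $A_+$, because the $h_0$-weights on $\g^{x_0}$ are nonpositive. The form pairs $A_-$ perfectly with $A_+/C$, and $C$ is dual to $C^*=\g^{S_t}_{-1}\cap\g^{e_0}\subset\f n^-$.

Consider $y=x_0+x'$, where
\begin{equation}\label{xprime}
x'\in(\f n^-\cap\g^{e_0})(F)\ \text{ has all its $S_t$-weights in }(-2,-1).
\end{equation}
Fourier expansion along $C$ gives
\begin{equation}\label{expand}
\cF_{S_{t-\epsilon},y}=\sum_{x''\in C^*(F)}\cF^-_{y+x''},
\end{equation}
where $\cF^-_{y+x''}$ is the coefficient for $\psi_{y+x''}$ along $U_{S_t}\exp(A_-\oplus C)$. By the root exchange lemma \cite[\S7.1]{GRS}, each of $\cF^-_{y+x''}$ and $\cF_{S_{t+\epsilon},y+x''}$ is an integral of translates of the other, over the adelic points of $A_-$ or of $A_+/C$. In particular they vanish on $\Pi$ simultaneously, and
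\begin{equation}\label{exchange}
\cF^-_{x_0}(g)=\int_{A_-(\A)}\cF_{S_{t+\epsilon},x_0}(\exp(X)g)\,dX .
\end{equation}

We claim that if $t>0$ is not critical and $x'\ne0$ satisfies (\ref{xprime}), then $(S_t,x_0+x')$ does not occur. Suppose it does, and increase $t$. At each critical value, (\ref{expand}) and root exchange allow us to continue after adding some $x''$ to $x'$. The sum is nonzero, since $x'$ and $x''$ have different weights. All these weights decrease with $t$, so there is a first value $t_1$ at which one of them reaches $-2$. As $U_{S_{t_1}}\subset U_{S_{t_1-\epsilon}}$, the resulting pair occurs at $t_1$ as well.

Its leading term is a point of the Slodowy slice $x_0+\g^{e_0}$ other than $x_0$, so its orbit has dimension greater than 200. Thus $S_{t_1}\in\cS$. The highest weight vector of $[m]\subset\g_{-j}$ has $S_t$-weight $m-1-tj$. Hence $t_1=(m+1)/j$ for some entry of (\ref{graded}), and $t_1\ge1$. This gives $|S_{t_1}|^2\ge80$, contrary to our assumption, and proves the claim.

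For $y=x_0$, it follows that only $x''=0$ contributes to (\ref{expand}). So the left side of (\ref{exchange}) is $\cF_{S_{t-\epsilon},x_0}$. Consequently, if $\cF_{S_{t+\epsilon},x_0}$ is nonzero on $\Pi$ and transforms by $|a|^\nu$ under left translation by $z(a)$, then $\cF_{S_{t-\epsilon},x_0}$ is nonzero on $\Pi$ and transforms by $|a|^{\nu-d_t}$. Here $d_t$ is the trace of $z$ on $A_+/(A_+\cap\g^{x_0})$. The same conclusion holds at negative critical values, as one sees by replacing $z$ with $-z$ and using the inverse of (\ref{exchange}).

For $t$ large, $\cF_{S_t,x_0}$ is a Whittaker coefficient of $\Phi_P$. It is nonzero on $\Pi$ because $\tau$ is generic, and it has $\nu=90$. For $t$ very negative it is a Whittaker coefficient of the constant term along the opposite parabolic. That parabolic is conjugate to $P$ by a Weyl element taking $z$ to $-z$, so there $\nu=-90$. Therefore $\sum_td_t=180$. But each root space of $\f n$ lies in $A_+$ for exactly one $t$, so $\sum_td_t=176$ by (\ref{traces}). This is a contradiction.
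\end{proof}

\begin{lem}\label{lem:compact}
The set $\cS$ is compact.
\end{lem}
\begin{proof}
Cut $\f a$ into finitely many faces by the hyperplanes on which a root equals 1 or 2. On each face $U_S$, $\g^S_{\ge-2}$ and $\g^S_{-2}$ are constant, so $\cS$ is a union of faces. Let $(S,y)$ exhibit $S$ as an element of $\cS$.

If $S'$ is in the closure of the face of $S$, then $U_{S'}\subset U_S$ and $y\in\g^{S'}_{\ge-2}$, so $(S',y)$ occurs. The flow of $S-S'$ contracts the new leading term to the old one, so the orbit dimension does not drop. Hence $\cS$ is closed.

If the face of $S$ is unbounded, it contains a ray $S+\R_{\ge0}Z$ with $Z\neq0$. Then $Z$ centralizes the leading term of $y$, and every root positive on $Z$ exceeds 2 on $S$. Thus (\ref{coefficient}) factors through the constant term along the parabolic subgroup defined by $Z$. By Proposition~\ref{prop:residue} this parabolic is conjugate to $P$, so the leading term is conjugate into $\f m$. Its orbit then lies in the closure of the orbit of $x_0$, which has dimension 200. This is a contradiction.
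\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fourier}]
Choose $S\in\cS$ of maximal length. It is a vertex of the above arrangement, hence rational, and $|S|^2\ge80$. Let $(S,y)$ be a corresponding pair, with leading term $x$. There is an $\f{sl}_2$-triple $(e,h,x)$ over $F$ such that $Z=S-h$ centralizes it. After conjugating by $G(F)$ we may assume $h,Z\in\f a$, and they are orthogonal.

Suppose $Z\ne0$, and put $S'=S+\epsilon Z$. Then $y\in\g^{S'}_{\ge-2}$, and $U_{S'}/U_S$ is abelian. Fourier expansion along this quotient shows that $(S',y+y'')$ occurs for some $y''\in\g^S_{-1}(F)$. The leading term is still $x$, and $|S'|>|S|$, which is impossible. Hence $S=h$. As $h$ has integer eigenvalues, $\psi_y=\psi_x$ on $U_h$.

Now take a place $v\notin\Sigma$ of odd residue characteristic at which Proposition~\ref{prop:unitary} holds. The twisted Jacquet module of $\Pi_v$ with respect to $(U_h,\psi_x)$ is nonzero. By exactness and part 1) of Proposition~\ref{prop:types}, the same is true of a representation induced from a character of $P$ or $Q$. By \cite[I.11, II.1.3]{MW1}, this forces $x$ to lie in the closure of the Richardson orbit, which is $\cO$. Since $|h|^2\ge80$, Lemma~\ref{lem:norm} gives $x\in\cO$. Conjugating by $W$, we may take $h=2z$.
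\end{proof}

\section{Fourier coefficients over the residue field}\label{sec:finite}

Let $k$ be a finite field of large characteristic. By Lang's theorem, the $G(k)$-orbits in $\cO(k)$ correspond to the seven conjugacy classes $\gamma$ of $\Sm$, where $\gamma$ is the image of Frobenius under (\ref{gammax}). For a generic $x\in\g_{-1}(k)$ of class $\gamma$, the group $M_x(k)$ is the centralizer $Z(\gamma)$. For a representation $V$ of $G(k)$, let $V(\gamma)$ be the $\psi_x$-eigenspace of $N(k)$ in $V$. It carries an action of $Z(\gamma)$, and its dimension is the multiplicity of $V$ in Kawanaka's generalized Gelfand--Graev representation attached to $x$.

We write $\varphi_{d,b}$ for a representation of $W$ of dimension $d$ with $b(\varphi)=b$. The dimension of $V_\varphi$ is a polynomial in $|k|$, with leading coefficient $1/n_\varphi$. Let $\mathcal E$ be Lusztig's family containing $\varphi_{4480,16}$. The following facts are in the tables of \cite[Chapter 13]{Ca}.

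The family $\mathcal E$ is stable under tensoring with $\sgn$, and its 17 members have distinct dimensions. So $\varphi\otimes\sgn\cong\varphi$ for $\varphi\in\mathcal E$. Seven members are listed in Table~\ref{tab:family}, and all the others have $n_\varphi\ge6$. The closure of each orbit in the table contains $A_4+A_3$. The closures of the first five, but not of the last two, contain $A_5+A_1$.

\begin{table}[h]
$$\begin{array}{|c|c|c|c|}\hline
\text{orbit}&\text{dimension}&\text{Springer representation }\varphi&n_\varphi\\ \hline
E_8(a_7)&208&\varphi_{4480,16}&120\\
E_7(a_5)&206&\varphi_{7168,17}&12\\
D_6(a_2)&204&\varphi_{4200,18}&8\\
E_6(a_3)+A_1&204&\varphi_{3150,18}&6\\
A_5+A_1&202&\varphi_{2016,19}&6\\
D_5(a_1)+A_2&202&\varphi_{1344,19}&4\\
A_4+A_3&200&\varphi_{420,20}&5\\ \hline
\end{array}$$
\caption{Seven members of the family $\mathcal E$.}\label{tab:family}
\end{table}

\begin{thm}[{\cite[Theorem 11.2]{L2}; see also \cite{GM}}]\label{thm:mass}
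Among the nilpotent orbits with a generalized Gelfand--Graev representation containing $V_\varphi$, there is a unique one of largest dimension. It equals $\cO$ if and only if $\varphi\in\mathcal E$. In that case
\begin{equation}\label{mass}
\sum_\gamma\frac{\dim V_\varphi(\gamma)}{|Z(\gamma)|}=\frac1{n_\varphi},
\end{equation}
the sum being over the conjugacy classes of $\Sm$.
\end{thm}

For $R=P$ or $Q$, let $I_R=\Ind_{R(k)}^{G(k)}1$. Let $Y_R$ be the set of conjugates $R'$ of $R$ whose nilradical $\f n_{R'}$ contains $x$. Since $\cO$ is the Richardson orbit of $R$, this is a finite set on which $M_x\cong\Sm$ acts transitively. The set $Y_P$ is a point, because $P$ is the Jacobson--Morozov parabolic of $\cO$.

\begin{lem}\label{lem:Y}
$I_R(\gamma)$ is the permutation representation of $Z(\gamma)$ on $Y_R(k)$. If $V_\varphi\subset I_R$ and $V_\varphi(\gamma)\ne0$, then $\varphi\in\mathcal E$.
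\end{lem}
\begin{proof}
View $I_R$ as the functions on the rational conjugates $R'$ of $R$. There is one eigenfunction for each $N(k)$-orbit on which $\psi_x$ is trivial on $N\cap R'$. This condition says that $x+\f p$ meets $\f n_{R'}$, where $\f p=\g_{\ge0}$.

The affine space $x+\f p$ is the product of $N$ with the Slodowy slice at $x$, so it meets $\overline\cO$ exactly in the free orbit $N\cdot x$. Hence the points of $Y_R$ in the $N$-orbit of $R'$ correspond to the orbits of $N\cap R'$ on the affine space $(x+\f p)\cap\f n_{R'}$. These orbits are closed and finite in number, so there is just one. With Lang's theorem this proves the first statement.

Now suppose that $I_R$ meets the generalized Gelfand--Graev representation of any nilpotent $x'$, with neutral element $h'$. The same computation shows that $x'+\g^{h'}_{\ge-1}$ meets some $\f n_{R'}$. Contracting by $h'$ gives $x'\in\overline\cO$. The second statement now follows from Theorem~\ref{thm:mass}.
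\end{proof}

\begin{lem}\label{lem:seven}
1) For each $\gamma$ there is a unique constituent $V_{\varphi(\gamma)}$ of $I_P$ with $V_{\varphi(\gamma)}(\gamma)\ne0$. The map $\gamma\mapsto\varphi(\gamma)$ is a bijection onto the representations in Table~\ref{tab:family}, and $n_{\varphi(\gamma)}=|Z(\gamma)|$.

2) If $\gamma$ is a 5-cycle then $I_Q(\gamma)=0$. If $\gamma$ is trivial or a double transposition, then $V_{\varphi(\gamma)}$ is the only constituent $V$ of $I_Q$ for which $V(\gamma)$ has a nonzero $Z(\gamma)$-fixed vector.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:Y}, each $I_P(\gamma)$ is a line on which $Z(\gamma)$ acts trivially. The $W$-module corresponding to $I_P$ is $H^*(\cB_{x_0})$, so it contains all seven representations in the table. By (\ref{mass}), each of them has $V_\varphi(\gamma)\ne0$ for at least one $\gamma$. As there are only seven classes, each has this property for exactly one. Then (\ref{mass}) gives $n_\varphi=|Z(\gamma)|$, proving 1).

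In the same way, $I_Q$ contains the first five representations in the table but not the last two. Their classes $\gamma$ are those with $|Z(\gamma)|\ge6$, namely all but the 4-cycles and 5-cycles. In particular $Y_Q(k)\ne\emptyset$ when $\gamma=1$. Frobenius then commutes with a transitive group action and has a fixed point, so it acts trivially. By twisting, $Y_Q(k)$ is the fixed point set of $\gamma$ for every $\gamma$.

Let $\Gamma\subset\Sm$ be the stabilizer of a point of $Y_Q$. We have just seen that it contains an element of order 6 and a double transposition. If it contained a 4-cycle or a 5-cycle, Lemma~\ref{lem:Y} and (\ref{mass}) would give a constituent of $I_Q$ with $\varphi\in\mathcal E$ and $n_\varphi\le5$. There is none. Hence $\Gamma=\f S_3\times\f S_2$, and $Y_Q$ is the set of two-element subsets of $\{1,\dots,5\}$.

A 5-cycle fixes no such subset. If $\gamma$ is trivial or a double transposition, $Z(\gamma)$ is transitive on the subsets fixed by $\gamma$. The fixed vectors in $I_Q(\gamma)$ then form a line, and $V_{\varphi(\gamma)}$ accounts for it.
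\end{proof}

\begin{prop}\label{prop:match}
Let $\delta\in\Alt$ and $V=J(c(\delta)q^z)^{\cK^+}$. Suppose that $V(\gamma)$ has a nonzero $Z(\gamma)$-fixed vector. Then $\gamma$ and $\delta$ are conjugate in $\Sm$, except possibly when $\delta$ has order 3 and $\gamma$ is odd.
\end{prop}
\begin{proof}
Suppose first that $\delta$ does not have order 3. By Proposition~\ref{prop:types}, $V\subset I_P$, so $\varphi(\gamma)$ occurs in $A(c(\delta)q^z)$. Compare Table~\ref{tab:family} with parts 2) and 3) of that proposition, recalling that $\varphi(\gamma)\otimes\sgn\cong\varphi(\gamma)$. For $\delta$ of order 1, 2 or 5, the only possibility for $\varphi(\gamma)$ is $\varphi_{4480,16}$, $\varphi_{4200,18}$ or $\varphi_{420,20}$, respectively. Thus $|Z(\gamma)|$ is 120, 8 or 5, and $\gamma$ is conjugate to $\delta$.

If $\delta$ has order 3, then $V\subset I_Q$. Suppose that $\gamma$ is even but not a 3-cycle. By Lemma~\ref{lem:seven}, $A(c(\delta)q^z)$ contains $\varphi_{4480,16}$ or $\varphi_{4200,18}$. The first is excluded by part 3) of Proposition~\ref{prop:types}. The second is excluded by part 2), since $D_6(a_2)$ and $E_6(a_3)+A_1$ are distinct orbits of the same dimension.
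\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Take $x$ as in Theorem~\ref{thm:fourier}, and let $K$ be the quintic algebra defined by $\gamma_x:\operatorname{Gal}(\bar F/F)\to\Sm$. There is a pure tensor $\Phi\in\Pi$ with $\cF_{2z,x}(1)\ne0$. Enlarge $\Sigma$ so that the following hold for $v\notin\Sigma$:
\begin{itemize}
\item the residue characteristic is large, and $\psi_v$ is unramified;
\item $\Phi$ is spherical at $v$, and $c_v=c(\delta_v)$;
\item $x$ is integral with generic reduction, and $M_x$ is finite \'etale over the integers of $F_v$.
\end{itemize}
The reduction of $x$ then has class $\gamma_v=\gamma_x(\operatorname{Frob}_v)$.

Fix $v\notin\Sigma$, with uniformizer $\varpi$. Varying the component of $\Phi$ at $v$ gives an $(N(F_v),\psi_x)$-equivariant functional $\ell$ on $\Pi_v$ which is nonzero on the spherical vector $f^\circ$. Put $\cK'=z(\varpi)^{-1}\cK z(\varpi)$ and
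\begin{equation}\label{average}
f'=\int_{N(F_v)\cap\cK'}\overline{\psi_x(n)}\,\Pi_v(n)f^\circ\,dn .
\end{equation}
Then $\ell(f')$ is a positive multiple of $\ell(f^\circ)$, so $f'\ne0$.

The congruence subgroup $\cK'^+$ is the product of its intersections with $N$ and with the opposite parabolic. The character $\psi_x$ is trivial on the first, and the second lies in $\cK$. Since $\cK'^+$ is normal in $\cK'$, it follows that $f'$ is fixed by $\cK'^+$. The integral points of $M_x$ lie in $\cK\cap\cK'$ and preserve $\psi_x$, so they also fix $f'$. Translating by $z(\varpi)$, we obtain a nonzero $Z(\gamma_v)$-fixed vector in $V(\gamma_v)$, where $V=\Pi_v^{\cK^+}$. By Proposition~\ref{prop:match}, $\gamma_v$ is conjugate to $\delta_v$ unless $\delta_v$ has order 3 and $\gamma_v$ is odd.

To remove this exception, write $\mathbb E$ for the Dirichlet mean over places,
$$\mathbb E[f_v]=\lim_{s\to1^+}\Big(\log\frac1{s-1}\Big)^{-1}\sum_{v\notin\Sigma}f_vq_v^{-s}.$$
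Rankin--Selberg theory \cite{JS,Sh} for the distinct cuspidal representations $1,\tau_4,\tau_5$ gives
$$\mathbb E\big[(1+\operatorname{tr}\varrho_4(\delta_v)-\operatorname{tr}\varrho_5(\delta_v))^2\big]=3 .$$
The summand is 9 when $\delta_v$ has order 3, so those places have upper density at most $\frac13$. If the image of $\gamma_x$ contained an odd permutation, $\gamma_v$ would be odd on a set of density $\frac12$. Hence the image lies in $\Alt$, and $c_v=c(\gamma_v)$ for all $v\notin\Sigma$.

Finally, $\mathbb E[(\operatorname{tr}\varrho_4(\gamma_v))^2]=1$ because $\tau_4$ is cuspidal. By Chebotarev's theorem, $\varrho_4$ is irreducible on the image of $\gamma_x$. The proper subgroups of $\Alt$ have order at most 12, so the image is all of $\Alt$, and $K$ is a field. This proves Theorem~\ref{thm:main}. \qed

\begin{proof}[Proof of Corollary~\ref{cor:maass}]
By \cite{KS}, $\Sym^4\pi'$ fails to be cuspidal exactly when one of $\pi'$, $\Sym^2\pi'$, $\Sym^3\pi'$ has a nontrivial self-twist. This condition on Satake parameters is invariant under $\operatorname{Aut}(\C)$, so $\Sym^4\pi'$ is cuspidal.

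Rankin--Selberg theory for the first four symmetric powers gives $\mathbb E[a_v^{2j}]=1,2,5,14$ for $j=1,2,3,4$, and likewise for $a_v'$. The terms with $q_v^{-ks}$, $k\ge2$, are negligible here. Indeed, if $|\alpha|\ge1$ is the larger Satake parameter, then $|\alpha|\le q^{1/9}$ gives $|\alpha|^{8k}q^{-k}\le|\alpha|^8q^{-(k+8)/9}$, and $\sum|\alpha|^8q^{-s}$ converges for $s>1$.

Let $p(X)=X(X-1)(X-3)(X-4)$. These moments give $\mathbb E[p(a_v^2)+p(a_v'^2)]=0$. With $\beta=\frac{1+\sqrt5}2$, the summand vanishes when $a_v$ lies in
$$\Omega=\{0,\pm1,\pm2,\pm\beta,\pm\beta^{-1}\}.$$
For any other element of $\Z[\beta]$ we have $m=\max(a_v^2,a_v'^2)\ge5$. Since $p\ge-\frac94$ on $\R$ and $p(5)=40$, the summand is then at least a positive constant times $m^4$. Consequently, a polynomial in $a_v,a_v'$ of degree at most 8 has mean zero if it vanishes at all places with $a_v\in\Omega$.

The trace $a^3-2a$ of the symmetric cube is rational for $a\in\Omega$. So $((a_v^3-2a_v)-(a_v'^3-2a_v'))^2$ has mean zero. This mean would be 2 if the symmetric cubes were distinct, and therefore $\Sym^3\pi\cong\Sym^3\pi'$.

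If $\pi'$ were a twist of $\pi$, then $a_v^2=a_v'^2$, and the values $\pm\beta^{\pm1}$ would not occur. Then $a_v^2(a_v^2-1)(a_v^2-4)$ would have mean zero, whereas its mean is $5-10+4=-1$. Thus Theorem~\ref{thm:main} applies, and $a_va_v'=\operatorname{tr}\varrho_4(\operatorname{Frob}_v)$.
\end{proof}

\noindent{\bf Remarks:}

1) The equality of central characters in Theorem~\ref{thm:main} costs nothing. Since $\Lambda^2\Sym^3\pi=(\Sym^4\pi\otimes\omega)\boxplus\omega^3$, the other hypotheses force the two central characters to have the same cube. A twist of $\pi'$ by a character of order dividing 3 then makes them equal, without changing $\Sym^3\pi'$.

2) The representation $\Pi$ depends only on $\tau_4$ and $\tau_5$. These are unchanged if $\pi_v$ and $\pi_v'$ are interchanged, or are both twisted by the unramified quadratic character. This is the source of the ambiguity described in the introduction, and removing it will require something beyond $\Pi$.

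\end{document}
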